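# A Tauberian theorem on homogeneous groups, and Littlewood–Paley and Riesz transform characterizations of $H^p$ for all $p>0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which Schwartz kernels give a Littlewood–Paley characterization of the Hardy spaces on a homogeneous group. The criterion is a representation-theoretic Tauberian condition that does not depend on $p$. We deduce that every Schwartz function with nonzero integral gives a radial maximal characterization of $H^p$. We then extend the singular integral characterization of Christ and Geller from $H^1$ to every $p>0$. In particular, on every stratified group, $H^p$ is characterized by finitely many higher-order Riesz transforms.

## 1. Introduction

On $\mathbb R^n$, the space $H^p$ has three classical descriptions, valid for every $p>0$:

- by the $g$-function of any kernel with mean zero whose Fourier transform vanishes identically on no ray [U];
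- by the radial maximal function of any Schwartz function with nonzero integral [FeS];
- by the Riesz transforms up to a sufficiently high order [SW, CZ, FeS].

On a homogeneous group $G$, the best results I know are the following.

**Square functions.** Folland and Stein [FoS, Theorem 7.28] treated $g$-functions built from the heat kernel of a stratified group. Sato [Sa] treated kernels that are *assumed* to satisfy a Calderón reproducing formula whose dual kernels have many vanishing moments. The theory of Hu, Rottensteiner, Ruzhansky and van Velthoven [HRRV] also assumes a reproducing formula.

**Maximal functions.** The radial characterization in [FoS, Corollary 4.17] requires the dilates of the kernel to commute. Such kernels exist [Dz], and recent work such as [BV] retains this hypothesis.

**Singular integrals.** Christ and Geller [CG] characterized $H^1$, using first-order Riesz transforms in the stratified case. The flag and product versions [CCLLO, CFLY] also concern $H^1$. I know of no result for small $p$ on any non-abelian homogeneous group, including the Heisenberg group.

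We prove all three descriptions for all $p>0$. Let $\mathcal S_0$ be the space of Schwartz functions with all moments zero, and let $\varphi_t$ denote the $L^1$-normalized dilate of $\varphi$. For a finite family $\varphi=(\varphi^\ell)$ and a unitary representation $\pi$, put
$$g_\varphi f=\Big(\sum_\ell\int_0^\infty|f*\varphi^\ell_t|^2\frac{dt}t\Big)^{1/2},\qquad \widehat k(\pi)=\int_Gk(y)\pi(y)^{-1}dy .$$

**Theorem A.** For a finite family $\varphi\subset\mathcal S(G)$, the following are equivalent.

- **(T)** If $\pi$ is a nontrivial irreducible unitary representation and $\widehat{\varphi^\ell_t}(\pi)v=0$ for all $t,\ell$, then $v=0$.
- **(L)** Every bounded continuous $f$ with $f*\varphi_t^\ell=0$ for all $t,\ell$ is constant.
- **(C)** There are $\eta^\ell\in\mathcal S_0$ with $\sum_\ell\int_0^\infty\varphi^\ell_t*\eta^\ell_t\,\frac{dt}t=\delta$.

If every $\varphi^\ell$ has mean zero, these are also equivalent to each of the following.

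- **(E)** For some $p\in(0,\infty)$, $\|f\|_p\le C\|g_\varphi f\|_p$ for all $f\in\mathcal S_0$.
- **(H)** For every $p\in(0,\infty)$, $\|f\|_{H^p}\approx\|g_\varphi f\|_p$ on $H^p$, and every $f\in\mathcal S'$ with $g_\varphi f\in L^p$ differs from an element of $H^p$ by a polynomial.

On $\mathbb R^n$, (T) is the classical condition on rays. Theorem A shows that Sato's hypothesis is necessary, and replaces it by conditions that can be checked. For example, if $h\in\mathcal S$ and $\int h\ne0$, then $h-h_2$ satisfies (L). So does the horizontal gradient of $h$ on a stratified group.

**Corollary B.** Let $\varphi\in\mathcal S$ with $\int\varphi\neq0$, and let $0<p<\infty$. Then $\|f\|_{H^p}\approx\|\sup_{t>0}|f*\varphi_t|\,\|_p$ for all $f\in\mathcal S'$.

**Theorem C.** On every homogeneous group of dimension $n$ there are $2n$ singular integral kernels $K_{j,\pm}$, homogeneous and smooth away from the identity, such that for every $0<p<\infty$,
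$$\|f\|_{H^p}\approx\sum_{j,\pm}\|f*K_{j,\pm}\|_p\qquad(f\in L^2).$$

**Theorem D.** Let $\mathcal L$ be a positive Rockland operator of degree $\nu$ on a graded group, for instance a sub-Laplacian on a stratified group ($\nu=2$). Let $X_1,\dots,X_n$ be a homogeneous basis of left-invariant vector fields, of degrees $a_j$. For every $0<p\le1$ there is $m$ such that
$$\|f\|_{H^p}\approx\sum_{j=1}^n\sum_{k=0}^m\big\|X_j^k\mathcal L^{-ka_j/\nu}f\big\|_p\qquad(f\in L^2).$$

In B, C and D, neither side is assumed finite. On a stratified group, $X_j^k$ is a linear combination of products of $ka_j$ horizontal fields. So Theorem D also holds with the usual horizontal Riesz transforms of bounded order. Our proof gives no explicit value of $m$.

**Methods and credit.** Condition (T) is of Rockland type, and our induction over central quotients follows the pattern of [HN, G2]. We give a direct proof that does not use those theorems. The absorption argument in §4 descends from [ST, Sa], and Lemma 4 is a tent-space argument in the style of [CMS].

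For Theorems C and D, the Euclidean subharmonicity of powers of harmonic gradients is unavailable. We instead split $f$ into pieces that are analytic along a single one-parameter subgroup, in analogy with the cone decomposition of [Ca]. One-dimensional $H^p$ theory controls a directional square function of each piece, and Theorem A reassembles these estimates.

## 2. Preliminaries

We use exponential coordinates with respect to $X_1,\dots,X_n$, with weights $1\le a_1\le\dots\le a_n$, dilations $A_t$, and $Q=\sum a_j$. Thus $x^{-1}=-x$, and $(xy)_j-x_j-y_j$ is a polynomial in the coordinates $x_i,y_i$ with $i<j$. We write
$$\sigma_t=t^{-Q}\sigma\circ A_{1/t},\qquad f*k(x)=\int f(xy^{-1})k(y)\,dy,\qquad \tilde k(x)=\overline{k(x^{-1})}.$$

Fix a symmetric subadditive homogeneous norm $|\cdot|$ [HS]. The weights $w_R(x)=(1+|x|/R)^{-L}$ satisfy
$$(1+|y|/R)^{-L}\le \frac{w_R(x)}{w_R(xy^{-1})}\le(1+|y|/R)^L.\tag{2.1}$$

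Put $\|\sigma\|_{(k)}=\max_{|\alpha|\le k}\sup_x(1+|x|)^k|\partial^\alpha\sigma(x)|$. The grand maximal function is
$$\mathcal Mf=\sup\{|f*\sigma_t|:t>0,\ \|\sigma\|_{(k)}\le1\},$$
and $\|f\|_{H^p}=\|\mathcal Mf\|_p$. All sufficiently large $k$ give equivalent quasi-norms, and $H^p=L^p$ for $p>1$ [FoS, Chs. 2–3].

We say that $\sigma$ has *$d$ vanishing moments* if it is orthogonal to the polynomials of homogeneous degree less than $d$. A distribution $f\in\mathcal S'$ is a polynomial exactly when $f*\sigma=0$ for all $\sigma\in\mathcal S_0$.

We use four standard facts.

**(F1)** (Taylor's formula; see [Sa, Lemma 3.2].) Given $k,L$, there are $d,k'$ such that
$$\|\tau_s*\sigma\|_{(k)}+\|\sigma*\tau_s\|_{(k)}\lesssim\min(s,1/s)^L\|\sigma\|_{(k')}\|\tau\|_{(k')}$$
whenever $s\le1$ and $\tau$ has $d$ vanishing moments, or $s\ge1$ and $\sigma$ has $d$ vanishing moments. For $s\le1$, no moments are needed when $L=0$, and $\int\tau=0$ suffices when $L=1$.

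**(F2)** ([FoS, Chs. 1 and 6], [CGGP, §2].) Let $\mathcal K$ be the space of distributions homogeneous of degree $-Q$ and smooth off $0$. It is a convolution algebra, and it preserves $\mathcal S_0$ by convolution on either side. For $K\in\mathcal K$, the map $f\mapsto f*K$ is bounded on $H^p$ for $0<p<\infty$. For $\zeta\in\mathcal S_0$,
$$K_\zeta:=\int_0^\infty\zeta_t\,\frac{dt}t\in\mathcal K,$$
and the truncated convolution operators converge strongly on $L^2$. The operator norm of $K_\zeta$, and its size on a fixed annulus, are bounded by a seminorm of $\zeta$.

**(F3)** ([FoS, Ch. 7].) If $\varphi\in\mathcal S$ has mean zero, then $\|g_\varphi f\|_p\lesssim\|f\|_{H^p}$ for $0<p<\infty$.

**(F4)** (Fefferman–Stein; see [Sa, Lemma 2.3].) Let $M$ be the Hardy–Littlewood operator and $M_rh=(M|h|^r)^{1/r}$. If $r<\min(p,2)$, then $M_r$ is bounded on $L^p(G;L^2(dt/t))$.

By (F1), if $\zeta,\sigma\in\mathcal S_0$ and $K_\zeta=\delta$, then
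$$\sigma=\int_0^\infty\zeta_t*\sigma\,\frac{dt}t=\int_0^\infty\sigma*\zeta_t\,\frac{dt}t\quad\text{in }\mathcal S.\tag{2.2}$$

Fix $\Phi\in\mathcal S$ whose Euclidean Fourier transform equals $1$ near $0$, and set $\psi=-\partial_t\Phi_t|_{t=1}$. Then $\psi\in\mathcal S_0$ and $K_\psi=\delta$.

Put $D_j=-iX_j$. For $b\in\mathcal S(\mathbb R)$, the operator $b(D_j)$ applies the Fourier multiplier $b$ along each line $s\mapsto x\exp(sX_j)$. Thus $b(D_j)f=f*\mu_{j,b}$, where $\mu_{j,b}$ is a measure on $\exp(\mathbb RX_j)$ with Schwartz density. Convolution with $\mu_{j,b}$ on either side preserves $\mathcal S$ and $\mathcal S_0$, continuously in $b$. Moreover
$$\mu_{j,b}*\mu_{j,b'}=\mu_{j,bb'},\qquad (\mu_{j,b})_t=\mu_{j,b(t^{a_j}\cdot)}.$$
If $b$ vanishes near $0$, then $b(D_j)$ annihilates polynomials.

## 3. Equivalence of (T), (L) and (C)

If (C) holds and $f*\varphi_t^\ell=0$ for all $t,\ell$, then (2.2) shows that $f$ is a polynomial. This gives (L). Applying (L) to the functions $\langle\pi(x)v,w\rangle$ gives (T). It remains to prove (T)$\Rightarrow$(C).

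The first lemma is a special case of the inversion theorems in [CG, G1, Ch]. We include a proof along the lines of [Ch].

**Lemma 1.** If a suitable seminorm of $\zeta\in\mathcal S_0$ is small, then $\delta-K_\zeta$ is invertible in $\mathcal K$.

*Proof.* Let $U=\{1/2<|x|<2\}$ and $|K|_k=\|K\|_{\rm op}+\|K\|_{W^{k,2}(U)}$. Here $\|K\|_{\rm op}$ is the common norm of left and right convolution by $K$ on $L^2$.

Put $K_\infty=(1-\chi)K$, where $\chi\in C_c^\infty(\{|x|<1/4\})$ equals $1$ near $0$. By homogeneity, the left- or right-invariant derivatives of $K_\infty$ of order at most $k$ have $L^2$ norm $\lesssim|K|_k$. On $U$,
$$K*K'=K*K'_\infty+K_\infty*K'-K_\infty*K'_\infty.$$
Differentiate the first and third terms with left-invariant fields, and the second with right-invariant fields. Using Cauchy–Schwarz for the third term, we obtain
$$|K*K'|_k\le C_k(|K|_k|K'|_0+|K|_0|K'|_k).$$

If $|K|_0$ is small, the convolution powers therefore satisfy $|K^i|_0\le2^{-i}$. Given $k$, choose $l$ with $C_k2^{-l}\le1/2$. Then
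$$|K^{i+l}|_k\le\tfrac12|K^i|_k+C_k2^{-i}|K^l|_k.$$
Hence $\sum_i|K^i|_k<\infty$ for every $k$, and the Neumann series converges in $\mathcal K$. ∎

**Lemma 2.** If the functions $\varphi_t^\ell*h$, with $t>0$ and $h\in\mathcal S_0$, span a dense subspace of $\mathcal S_0$, then (C) holds.

*Proof.* Write $\psi$ as a finite sum of such functions plus a remainder $\zeta$ as in Lemma 1. Since $K_{\varphi_t*h}=K_{\varphi*h_{1/t}}$, we get $\delta-K_\zeta=\sum_\ell K_{\varphi^\ell*h^\ell}$ with $h^\ell\in\mathcal S_0$. Take $\eta^\ell=h^\ell*(\delta-K_\zeta)^{-1}$. ∎

**Proof of (T)$\Rightarrow$(C).** We use induction on $n$. Suppose that (T) holds and (C) fails. The space
$$V=\{f\in\mathcal S': f*\varphi^\ell_t*h=0\text{ for all }t,\ell\text{ and all }h\in\mathcal S_0\}$$
is invariant under dilations and left translations. By Lemma 2 and Hahn–Banach, it contains a non-polynomial $f_0$. The field $Z=X_n=\partial/\partial x_n$ is central.

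*Step 1. For each $\sigma\in\mathcal S_0$ there is $\sigma'\in\mathcal S_0$ such that*
$$f*\sigma_t=t^{a_n}(Zf)*\sigma'_t\qquad(f\in V,\ t>0).\tag{3.1}$$

For $n=1$, take the Schwartz primitive of $\sigma$.

For $n>1$, integration in $x_n$ is a convolution homomorphism onto $\mathcal S(G/\exp\mathbb RZ)$ that commutes with dilations. The image of $\varphi$ satisfies (T), and hence (C) by induction. Lift its dual kernels to $\eta^\ell\in\mathcal S_0(G)$ by multiplying them by a test function of $x_n$ with integral $1$. By (2.2) on the quotient,
$$\sigma-\sum_\ell\int_0^\infty\varphi_t^\ell*\eta_t^\ell*\sigma\,\frac{dt}t\in\mathcal S_0$$
has zero integral in $x_n$. It therefore equals $Z\sigma'$ for some $\sigma'\in\mathcal S$. Since $Z$ maps the polynomials onto themselves, $\sigma'\in\mathcal S_0$. This proves (3.1) for $t=1$, and dilation gives the general case.

*Step 2. There are a continuous $u\ne0$ of polynomial growth, and a function $\kappa$ integrable against every polynomial weight, such that*
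$$u*\varphi_t^\ell=0\ \text{ for all }t,\ell,\qquad u*\kappa=u,\qquad\textstyle\int\kappa=0.\tag{3.2}$$

Since $ZV\subset V$, iteration of (3.1) shows that $Z^kf_0\neq0$ for every $k$. So the Fourier transform of $f_0$ in $x_n$ is not supported at frequency zero. Choose $b\in C_c^\infty(\mathbb R\setminus0)$ and $h\in C_c^\infty(G)$ with $u=h*b(D_n)f_0\ne0$. Then $u\in V$, and $u$ is smooth of polynomial growth.

Take $b_1\in C_c^\infty(\mathbb R\setminus0)$ equal to $1$ on $\operatorname{supp}b$. The function $u*\varphi_t^\ell$ is a polynomial fixed by $b_1(D_n)$, so it is zero. Also $Zu=u*\mu$, where $\mu$ is the measure associated with the multiplier $i\lambda b_1(\lambda)$. Apply (3.1) in the identity $u=u*\Phi+\int_0^1u*\psi_t\,dt/t$. This gives (3.2) with
$$\kappa=b_1(D_n)\Phi+\int_0^1t^{a_n}\,\mu*\psi'_t\,\frac{dt}t .$$

*Step 3. Passage to an irreducible representation.* We use Shnol's cutoff device. Fix $L$ large and set $u_R=w_Ru/\|w_Ru\|_2$. By (2.1), for $R\ge1$,
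$$\|(w_Ru)*k-w_R(u*k)\|_2\le LR^{-1}\|(1+|\cdot|)^Lk\|_1\,\|w_Ru\|_2.$$
Hence $\|u_R*\varphi_t^\ell\|_2\to0$ and $\langle u_R*\kappa,u_R\rangle\to1$ as $R\to\infty$.

Let $\mathcal P\subset L^\infty$ be the set of functions $\vartheta=\langle\pi(\cdot)v,v\rangle$ with $\pi$ unitary and $\|v\|\le1$. It is convex and weak\* compact, and its nonzero extreme points come from irreducible representations [Fo, §3.3]. Define
$$q_t(\vartheta)=\sum_\ell\|\widehat{\varphi_t^\ell}(\pi)v\|^2,\qquad c(\vartheta)=\operatorname{Re}\langle\widehat\kappa(\pi)v,v\rangle.$$
These are obtained by integrating $\vartheta$ against $L^1$ functions, so they are affine and weak\* continuous. Since $q_t\ge0$, the set $\mathcal F=\bigcap_t\{q_t=0\}$ is a closed face of $\mathcal P$.

In the right regular representation, $\widehat k(\pi)v=v*k$. A weak\* cluster point of the functions associated with $v=u_R$ therefore lies in $\mathcal F$ and has $c=1$. By Krein–Milman, some extreme point of $\mathcal F$ has $c\ge1$. It is a nonzero extreme point of $\mathcal P$, so it comes from an irreducible $\pi$ and a vector $v\ne0$. Since $\int\kappa=0$, this $\pi$ is nontrivial. That contradicts (T). ∎

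## 4. Two real-variable lemmas

Give $\mathbb G=G\times(0,\infty)$ the product $(x,t)(y,s)=(xA_ty,ts)$, with identity $\mathbf 1=(0,1)$, and the measure $dh=dy\,ds/s$. The weight
$$\omega(y,s)=(1+|y|+s)^2/s$$
satisfies $\omega(hh')\le\omega(h)\omega(h')$ and $\omega(y,s)\ge\max(s,1/s,1+|y|/s)$. For large $L$, $\omega^{-L}$ is integrable, and its integral in $y$ is bounded uniformly in $s$.

Given $p$, fix $r<\min(p,1)$ and $N>Q/r$. For a function $F$ on $\mathbb G$, put
$$F^*(z)=\sup_{h}|F(zh)|\,\omega(h)^{-N},\qquad\Gamma F(x)=\Big(\int_0^\infty|F(x,t)|^2\frac{dt}t\Big)^{1/2}.$$
Then $F^*$ is lower semicontinuous, and $F^*(zh)\le\omega(h)^NF^*(z)$. For $f\in\mathcal S'$, define
$$W_\sigma f(x,t)=f*\sigma_t(x),\qquad f^*=(W_\psi f)^*,\qquad\mathcal Gf=\Gamma f^*.$$

We say that $f$ has *order* $k_0$ if $|f*\sigma(0)|\le C_f\|\sigma\|_{(k_0)}$. We take $N$ so large, in terms of $k_0$, that $f^*$ is finite. Constants in this section may depend on $k_0$, but not otherwise on $f$. One value of $k_0$ serves for all of $H^p$ and $L^2$.

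Replacing $f$ by $y\mapsto f(xA_ty)$ translates every $W_\sigma f$ by $(x,t)$. So it suffices to prove pointwise estimates at $\mathbf1$.

By (2.2), $\psi$ satisfies (L). Section 3 therefore gives $\theta\in\mathcal S_0$ with $K_{\psi*\theta}=\delta$. For $\sigma\in\mathcal S_0$,
$$f*\sigma(0)=\iint W_\psi f(y,s)\,(\theta_s*\sigma)(y^{-1})\,dy\,\frac{ds}s.\tag{4.1}$$
By (F1), the last factor is $O(\omega(y,s)^{-L})$ for every $L$. Hence, for some $k$,
$$|W_\sigma f|\lesssim\|\sigma\|_{(k)}\,f^*.\tag{4.2}$$
The same proof works if $\sigma$ has only $d=d(N,k_0)$ vanishing moments, because (2.2) then converges in $\|\cdot\|_{(k_0)}$.

Put $\gamma=N-Q/r$ and
$$I_\varphi f(x,t)=\int_0^\infty\min(s/t,t/s)^\gamma M_r(f*\varphi_s)(x)\,\frac{ds}s.$$

**Lemma 3.** Let $\varphi,\sigma\in\mathcal S$, $\eta\in\mathcal S_0$ and $\varepsilon>0$. For some $k=k(N)$:

(a) $|W_{\varphi*\sigma}f(x,t)|\le\|\sigma\|_{(k)}\big(C_\varepsilon M_r(f*\varphi_t)(x)+\varepsilon f^*(x,t)\big)$.

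(b) With $\tau=K_{\varphi*\eta}*\psi$, we have $(W_\tau f)^*\le C_\varepsilon I_\varphi f+\varepsilon f^*$.

(c) If a family $(\varphi^\ell)$ satisfies (T), then $f^*\lesssim\sum_\ell I_{\varphi^\ell}f$.

*Proof.* For smooth $u$ and any $d\ge1$,
$$|u(0)|\le C_\varepsilon\Big(\int_{|x|<1}|u|^r\Big)^{1/r}+\varepsilon\max_{i_1,\dots,i_d}\sup_{|x|<1}|X_{i_1}\cdots X_{i_d}u|.$$
To see this, apply Taylor's formula along one-parameter subgroups. On a small Euclidean ball of radius $\epsilon$, it writes $u$ as a polynomial $P$ of degree less than $d$, with $P(0)=u(0)$, plus an error at most $C\epsilon^d$ times the last supremum. By finite dimensionality and scaling, $|P(0)|^r$ is at most a fixed constant times the average of $|P|^r$ on that ball.

Apply this inequality to $f*\varphi_s$, rescaled at $y$. Each $X_{i_1}\cdots X_{i_d}\varphi$ has $d$ vanishing moments, so (4.2) applies to it when $d$ is large. Since $B(y,s)\subset B(0,|y|+s)$, we get
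$$|W_\varphi f(y,s)|\le C_\varepsilon\,\omega(y,s)^{Q/r}M_r(f*\varphi_s)(0)+\varepsilon\,\omega(y,s)^Nf^*(\mathbf1).\tag{4.3}$$
Taking $s=1$ and integrating against $|\sigma(y^{-1})|$ proves (a).

For (b), write $\tau=\int\varphi_s*(\eta_s*\psi)\,ds/s$. By (F1) and the submultiplicativity of $\omega$,
$$\omega(h)^{-N}|W_\tau f(h)|\lesssim\int\omega(hh')^{-N}|W_\varphi f(hh')|\,\omega(h')^{-L}\,dh'$$
for every $L$. If $h=(x,t)$ and $h'=(y,s)$, then (4.3) gives
$$\omega(hh')^{-N}|W_\varphi f(hh')|\le C_\varepsilon\min(ts,1/(ts))^\gamma M_r(f*\varphi_{ts})(0)+\varepsilon f^*(\mathbf1).$$
Integrate in $h'$ and take the supremum over $h$. This proves (b).

For (c), sum (b) over the pairs $(\varphi^\ell,\eta^\ell)$ given by (C), and absorb the finite term $\varepsilon f^*$. ∎

For $p\le1$ we also use the functional
$$\rho(h)=\int\min(|h|^p,|h|^2),$$
which is finite on $L^2$. It satisfies $\rho(h+h')\le4\rho(h)+4\rho(h')$ and $\rho(ch)\le\max(c^p,c^2)\rho(h)$ for $c>0$.

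Splitting $F$ according to whether $\Gamma F(x)>1$, and using (F4) with exponents $p$ and $2$, gives $\rho(\Gamma M_rF)\lesssim\rho(\Gamma F)$. Young's inequality gives $\Gamma I_\varphi f\lesssim\Gamma M_rW_\varphi f$. Thus, under (T),
$$\|\mathcal Gf\|_p\lesssim\|g_\varphi f\|_p,\qquad\rho(\mathcal Gf)\lesssim\rho(g_\varphi f).\tag{4.4}$$

**Lemma 4.** If $\mathcal Gf\in L^p$, there is a polynomial $P$ with $\|f-P\|_{H^p}\lesssim\|\mathcal Gf\|_p$. If also $f\in L^2$, then $P=0$. For $p\le1$, every $f\in L^2$ satisfies $\rho(f)\lesssim\rho(\mathcal Gf)$.

*Proof.* For bounded, compactly supported $F$ on $\mathbb G$, let $\Pi F=\int F(\cdot,t)*\theta_t\,dt/t$. By duality and (F3), $\|\Pi F\|_q\lesssim\|\Gamma F\|_q$ for $1<q<\infty$. We claim that
$$\int\min(\mathcal M\Pi F,\lambda)^2\lesssim\int\min(\Gamma F^*,\lambda)^2\qquad(\lambda>0).\tag{4.5}$$

We may assume that the open set $\Omega=\{\Gamma F^*>\lambda\}$ has finite measure. Let $d(y)=\operatorname{dist}(y,\Omega^c)$. Split $F=F_0+F_1$, where $F_1=F1_{\{t>d(y)\}}$. Given $y$, let $x$ be a nearest point of $\Omega^c$.

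If $t>d(y)$, then $|F(y,t)|\le9^NF^*(x,t)$. Also $|F|\le4^NF^*$. Hence $\Gamma F_1\lesssim\min(\Gamma F^*,\lambda)$, and $\|\mathcal M\Pi F_1\|_2^2$ is bounded by a constant times the right side of (4.5).

If $t\le d(y)$, then $|F(y,t)|\le(18d(y)/t)^NF^*(x,s)$ for $d(y)\le s\le2d(y)$. Averaging in $s$ gives $|F(y,t)|\lesssim\lambda(d(y)/t)^N$. By (F1), $\mathcal M\theta(x)\lesssim(1+|x|)^{-Q-N-1}$ when the index $k$ of $\mathcal M$ is large. Therefore
$$\int_{\Omega^c}\mathcal M\Pi F_0\lesssim\lambda\int_\Omega\int_0^{d(y)}\Big(\frac{d(y)}t\Big)^N\Big(\frac t{d(y)}\Big)^{N+1}\frac{dt}t\,dy=\lambda|\Omega|.$$
So $\int\min(\mathcal M\Pi F_0,\lambda)^2\lesssim\lambda^2|\Omega|$, which proves (4.5).

For $p<2$, integrate (4.5) against $\lambda^{p-3}d\lambda$, first over $(0,\infty)$ and then over $(1,\infty)$. This gives
$$\|\Pi F\|_{H^p}\lesssim\|\Gamma F^*\|_p,\qquad\rho(\Pi F)\lesssim\rho(\Gamma F^*).$$
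For $p\ge2$ the first bound was already noted.

Apply these bounds to the restrictions $F_i$ of $W_\psi f$ to compact sets exhausting $\mathbb G$. If $\mathcal Gf\in L^p$, then $\Pi F_i$ is bounded in $H^p$, so a subsequence converges in $\mathcal S'$. The limit obeys the same bound by Fatou's lemma, and it differs from $f$ by a polynomial by (4.1). If $f\in L^2$, then $\Pi F_i\to f$ in $L^2$, and the remaining assertions follow from Fatou's lemma. ∎

## 5. Proofs of Theorem A and Corollary B

The implication (T)$\Rightarrow$(H) follows from (F3), (4.4) and Lemma 4, because $H^p$ contains no nonzero polynomial. The implication (H)$\Rightarrow$(E) is immediate.

**Proof of (E)$\Rightarrow$(T).** Applying (E) to Gaussian linear combinations and taking expectations extends it to Hilbert-space-valued functions whose components lie in $\mathcal S_0$. This is the Marcinkiewicz–Zygmund argument.

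Let $\pi$ be nontrivial and irreducible. Fix $w\ne0$ and put $U(x)=\pi(x)w$. Let $\chi_R=\chi\circ A_{1/R}$, where $0\ne\chi\in C_c^\infty$. By the mean value inequality, for $k\in\mathcal S$ and $R\ge1$,
$$\big\|(\chi_RU)*k(x)-\chi_R(x)\pi(x)\widehat k(\pi)w\big\|\lesssim R^{-1}w_R(x)\,\|(1+|\cdot|)^{L+1}k\|_1.$$
Use this with $k=\Theta\in\mathcal S_0$ and with $k=\Theta*\varphi_t^\ell$. In the second case, the last norm is $O(\min(t,1/t))$ by (F1).

Take $L>Q/p$. Apply the extended inequality (E) to $(\chi_RU)*\Theta$, divide by $R^{Q/p}$, and let $R\to\infty$. We obtain
$$\|v\|^2\le C\sum_\ell\int_0^\infty\|\widehat{\varphi_t^\ell}(\pi)v\|^2\frac{dt}t\qquad\text{for }v=\widehat\Theta(\pi)w,\tag{5.1}$$
with $C$ independent of $\Theta$.

These vectors form a $\pi$-invariant subspace. It is nonzero, since otherwise the components of $U$ would be bounded polynomials and $w$ would be invariant. So it is dense.

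The right side of (5.1) is a bounded quadratic form in $v$. This follows from a $TT^*$ argument and Schur's test, since $\|\tilde\varphi_s^\ell*\varphi_t^\ell\|_1\lesssim\min(s/t,t/s)$ by (F1). Thus (5.1) holds for every $v$, and (T) follows. ∎

**Proof of Corollary B.** Normalize $\int\varphi=1$. Condition (T) holds because $\widehat{\varphi_t}(\pi)v\to v$ as $t\to0$. Put $h=\sup_t|f*\varphi_t|$. Lemma 3(c) gives $f^*(x,t)\lesssim M_rh(x)$.

For $\sigma\in\mathcal S$, write
$$\sigma=\varphi*\sum_{i<d}(\delta-\varphi)^{*i}*\sigma+(\delta-\varphi)^{*d}*\sigma.$$
Convolution with $\delta-\varphi$ lowers the homogeneous degree of a polynomial by at least $1$, so the last term has $d$ vanishing moments. Apply Lemma 3(a) to the first term and (4.2) to the last. We get $\mathcal Mf\lesssim M_rh$ when the index of $\mathcal M$ is large.

Thus $h\in L^p$ implies $f\in H^p$. The order of $f$ is then bounded in terms of $p$, so repeating the argument gives a constant independent of $f$. The reverse inequality is immediate. ∎

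## 6. Proof of Theorem C

**Lemma 5.** Fix $j$. Let $b,b_1\in C_c^\infty$ be supported both in $(0,\infty)$ or both in $(-\infty,0)$, and let $\sigma\in\mathcal S_0$. Put $\zeta=\sigma*\mu_{j,b}$ and
$$\zeta^\sharp=K_\zeta*\mu_{j,b_1}=\int_0^\infty\sigma_t*\mu_{j,\,b(t^{a_j}\cdot)b_1}\,\frac{dt}t.$$
Then $\zeta^\sharp\in\mathcal S_0$, and for $f\in L^2$,
$$\|g_{\zeta^\sharp}f\|_p\lesssim\|f*K_\zeta\|_p\quad(0<p<\infty),\qquad\rho(g_{\zeta^\sharp}f)\lesssim\rho(f*K_\zeta)\quad(0<p\le1).$$

*Proof.* The integrand vanishes for $t$ outside a compact subset of $(0,\infty)$, so $\zeta^\sharp\in\mathcal S_0$. With $h=f*K_\zeta$, we have $f*\zeta_t^\sharp=b_1(t^{a_j}D_j)h$.

The coordinates $(y,s)\mapsto y\exp(sX_j)$, where $y_j=0$, have Jacobian $1$. On almost every line $y=\text{const}$, $h$ is an $L^2(\mathbb R)$ function with spectrum in a half-line, say the positive one. By Fubini, it suffices to show that
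$$\|gh\|_p\lesssim\|h\|_p,\qquad\rho(gh)\lesssim\rho(h)$$
for $h$ in the analytic Hardy space $H^2_+(\mathbb R)$. Here $g$ is the one-dimensional square function with multiplier $b_1$.

The first bound is classical. A function in $H^2_+\cap L^p$ belongs to analytic $H^p$, and its nontangential maximal function has $L^p$ norm $\lesssim\|h\|_p$ [Ga, Ch. II]. So its real $H^p$ norm is $\lesssim\|h\|_p$ [FeS], and (F3) applies on $\mathbb R$.

For the second bound we use Bourgain's analytic truncation [B]. Let $u=\log^+|h|$, so that $\|u\|_2^2\lesssim\rho(h)$. Let $O=\exp(-u-iHu)$, where $H$ is the Hilbert transform. This bounded analytic function satisfies
$$|O|=\min(1,1/|h|),\qquad|1-O|\le\min(2,|u+iHu|).$$
Choose an integer $k\ge2/p$, and put $h_0=(1-O)^kh$ and $h_1=h-h_0$. Both lie in $H_+^2$. Since $|h_1|\lesssim|Oh|=\min(|h|,1)$, we have $\|h_1\|_2^2\lesssim\rho(h)$. Also
$$\|h_0\|_p^p\lesssim\int_{|h|>1}|h|^p+\int|1-O|^2\lesssim\rho(h).$$
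Hence $\rho(gh)\lesssim\|gh_0\|_p^p+\|gh_1\|_2^2\lesssim\rho(h)$. ∎

**Proof of Theorem C.** Put
$$\sigma=\int_0^\infty e^{-s-1/s}(\psi*\tilde\psi)_s\,\frac{ds}s\in\mathcal S_0.$$
Then $\tilde\sigma=\sigma$, and $\langle\widehat{\sigma_t}(\pi)v,v\rangle=\int e^{-s-1/s}\|\widehat{\psi_{st}}(\pi)v\|^2\,ds/s$. Since $\psi$ satisfies (T), each $\widehat{\sigma_t}(\pi)$ is injective when $\pi$ is nontrivial and irreducible.

Choose a real $b_+\in C_c^\infty(0,\infty)$ with $\int b_+(s)\,ds/s=1$, and let $b_-(s)=b_+(-s)$. The family $(\mu_{j,b_\pm}*\sigma)_{j,\pm}$ satisfies (T). Indeed, a common null vector $v$ satisfies $b_\pm(t^{a_j}\pi(D_j))v=0$ for all $t$, all $j$ and both signs. By the spectral theorem, $v$ is fixed by every $\exp(\mathbb RX_j)$, and so $v=0$.

Let $\eta_{j,\pm}$ be the dual kernels given by (C). Applying the involution $k\mapsto\tilde k$ to the reproducing formula gives
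$$\delta=\sum_{j,\pm}K_{j,\pm},\qquad K_{j,\pm}:=K_{\zeta_{j,\pm}},\qquad\zeta_{j,\pm}=\tilde\eta_{j,\pm}*\sigma*\mu_{j,b_\pm}.$$

Form $\zeta_{j,\pm}^\sharp$ as in Lemma 5, with $b_1=b_\pm$. Since $\int b_\pm(t^{a_j}\lambda)\,dt/t=1/a_j$ for $\pm\lambda>0$, we have $a_jK_{\zeta^\sharp_{j,\pm}}=K_{j,\pm}$. Thus (2.2) applies to $\sum a_j\zeta_{j,\pm}^\sharp$, and the family $(\zeta^\sharp_{j,\pm})$ satisfies (L). By Lemma 4, (4.4) and Lemma 5,
$$\|f\|_{H^p}\lesssim\sum_{j,\pm}\|g_{\zeta_{j,\pm}^\sharp}f\|_p\lesssim\sum_{j,\pm}\|f*K_{j,\pm}\|_p.$$
The reverse inequality follows from (F2), since $|h|\lesssim\mathcal Mh$ for $h\in L^2$. ∎

## 7. Proof of Theorem D

Choose $0\le F\in C_c^\infty(0,\infty)$ with $\int F(s)\,ds/s=1$, and $F_1\in C_c^\infty(0,\infty)$ equal to $1$ on $\operatorname{supp}F$. Let $\kappa$ and $\kappa'$ be the convolution kernels of $F(\mathcal L^{1/\nu})$ and $F_1(\mathcal L^{1/\nu})$. They are Schwartz functions by Hulanicki's theorem [Hu]. They lie in $\mathcal S_0$, since they lie in $\mathcal L^k\mathcal S$ for every $k$. By the spectral theorem,
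$$K_\kappa=\delta,\qquad\kappa=\kappa*\kappa',\qquad R_{j,k}f:=X_j^k\mathcal L^{-ka_j/\nu}f=c_{j,k}\,f*K_{X_j^k\kappa},$$
with $c_{j,k}>0$. In particular $\|R_{j,k}f\|_p\lesssim\|f\|_{H^p}$ by (F2).

Put $\mathcal N(f)=\rho(\mathcal Gf)$. This is finite on $L^2$ by (4.4) and (F3). We shall prove that, for some $m$ and $C$,
$$\mathcal N(f)\le C\sum_{j}\sum_{k=0}^m\rho(R_{j,k}f)\qquad(f\in L^2).\tag{7.1}$$
Since $\lambda^{-p}\rho(\lambda h)\uparrow\|h\|_p^p$ as $\lambda\to\infty$, Theorem D follows by applying (7.1) to $\lambda f$ and using Lemma 4.

Suppose that (7.1) fails for all $m$ and $C$. Then there are $f_i\in L^2$ with $\mathcal N(f_i)>0$ and $\rho(R_{j,k}f_i)=o(\mathcal N(f_i))$ for each $j,k$. Define the linear spaces
$$\mathcal J=\{\zeta\in\mathcal S_0:\rho(g_\zeta f_i)=o(\mathcal N(f_i))\},\qquad\mathcal Z=\{\zeta\in\mathcal S_0:\rho(f_i*K_\zeta)=o(\mathcal N(f_i))\}.$$
By assumption, $q(D_j)\kappa\in\mathcal Z$ for every polynomial $q$. By (4.4), $\psi\notin\mathcal J$. We obtain a contradiction by showing that $\mathcal J=\mathcal S_0$.

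**Lemma 6.** The spaces $\mathcal J$ and $\mathcal Z$ are closed, $\mathcal J*\mathcal S\subset\mathcal J$, and $\mathcal J\subset\mathcal Z$.

*Proof.* We have $W_\psi(f*K_\zeta)=W_{K_\zeta*\psi}f$. So (4.2) and (F1) bound both $g_\zeta f$ and $\mathcal G(f*K_\zeta)$ by $C\|\zeta\|_{(k)}\mathcal Gf$, for some $k$. Together with Lemma 4, this proves closedness.

For $\zeta,\eta\in\mathcal S_0$, $\sigma\in\mathcal S$ and $\varepsilon>0$, Lemmas 3(a), 3(b) and 4 give
$$\rho(g_{\zeta*\sigma}f)+\rho(f*K_{\zeta*\eta})\le C_\varepsilon\,\rho(g_\zeta f)+\varepsilon\,\mathcal N(f).$$
Thus $\zeta\in\mathcal J$ implies $\zeta*\sigma\in\mathcal J$ and $\zeta*\eta\in\mathcal Z$. By (2.2), $\zeta$ is a limit of functions $\zeta*\eta$, so $\zeta\in\mathcal Z$. ∎

Let $\mathcal V$ be the space of continuous functions $u$ of polynomial growth such that $u*\zeta=0$ for all $\zeta\in\mathcal J$. Then
$$\zeta\in\mathcal S_0\ \text{ and }\ u*\zeta(0)=0\text{ for all }u\in\mathcal V\quad\Longrightarrow\quad\zeta\in\mathcal J.\tag{7.2}$$
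Indeed, if $\zeta\notin\mathcal J$, Hahn–Banach gives $u_0\in\mathcal S'$ with $u_0*\zeta(0)\ne0$ and $u_0*\zeta'(0)=0$ for all $\zeta'\in\mathcal J$. Since $\mathcal J*\mathcal S\subset\mathcal J$, each $u_0*\zeta'$ vanishes identically. Then $u=h*u_0$, with $h\in C_c^\infty$ close to $\delta$, lies in $\mathcal V$ and has $u*\zeta(0)\ne0$.

We prove the following statement by downward induction on $j$.

> $(P_j)$ Every $u\in\mathcal V$ is a polynomial in $x_j,\dots,x_n$ when the other variables are fixed.

The statement $(P_{n+1})$ is vacuous, and $(P_1)$ gives $\mathcal J=\mathcal S_0$ by (7.2). Assume $(P_{j+1})$. Write $X=X_j$, $D=D_j$, $a=a_j$, $\mu_b=\mu_{j,b}$ and $\Lambda=\|D\kappa'\|_1$.

*Step 1. If $\beta$ is a polynomial plus a Schwartz function, and $\beta$ vanishes near $[-\Lambda,\Lambda]$, then $\beta(D)\kappa\in\mathcal J$.*

Let $E_0(x)=e^{i(\xi_1x_1+\dots+\xi_jx_j)}P(x)$, with $\xi$ real and $P$ a polynomial. Put $E=E_0*\kappa$. By the triangular form of the group law,
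$$E(x\exp sX)=e^{i\xi_js}p_x(s),$$
where $p_x$ is a polynomial whose degree is bounded independently of $x$. If $|\xi_j|\le\Lambda$, this shows that $\beta(D)E=0$.

Suppose that $|\xi_j|>\Lambda$. For large $L$, the number $m_R=\sup w_R|E|$ is finite. From $DE=E*D\kappa'$ and (2.1),
$$\sup w_R|DE|\le(\Lambda+o(1))\,m_R\qquad(R\to\infty).$$
On the other hand, Markov's inequality gives
$$|(D-\xi_j)E(x)|=|p_x'(0)|\lesssim R^{-a}\sup_{|s|\le R^a}|p_x(s)|\lesssim R^{-a}m_R/w_R(x).$$
Hence $|\xi_j|m_R\le(\Lambda+o(1))m_R$, which forces $E=0$.

In both cases $E_0*\zeta=0$, where $\zeta=\beta(D)\kappa$. Evaluating at $0$ and using Fourier uniqueness in $\xi$, we find that
$$\int\zeta(x)P(x_{j+1},\dots,x_n)\,dx_{j+1}\cdots dx_n=0$$
for all $x_1,\dots,x_j$ and all polynomials $P$. (For $j=n$, this says $\zeta=0$.) By $(P_{j+1})$ and (7.2), $\zeta\in\mathcal J$.

*Step 2. For every $b\in C_c^\infty(\mathbb R)$, $b(D)\kappa\in\mathcal Z$.*

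Choose $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $[-\Lambda,\Lambda]\cup\operatorname{supp}b$. By the Weierstrass theorem, there are polynomials $q_l$ with $\chi q_l\to b$ in $C_c^\infty$. By Step 1 and Lemma 6,
$$(\chi q_l)(D)\kappa=q_l(D)\kappa-((1-\chi)q_l)(D)\kappa\in\mathcal Z.$$
Let $l\to\infty$ and use that $\mathcal Z$ is closed.

*Step 3. If $b_1\in C_c^\infty(\mathbb R\setminus0)$ and $\sigma\in\mathcal S_0$, then $\mu_{b_1}*\sigma\in\mathcal J$.*

We treat $b_1$ supported in $(0,\infty)$; the other half-line is the same. Take $\chi_0\in C_c^\infty(\mathbb R)$ with $\chi_0(0)=1$. For $B\ge1$, put $c_B(s)=\chi_0(B^{-1}\log s)$ on $(0,\infty)$.

By Step 2, $\zeta_B=\kappa*\mu_{c_B}\in\mathcal Z$. By Lemma 5, $\zeta_B^\sharp\in\mathcal J$. Therefore
$$\zeta_B^\sharp*\sigma=\int_0^\infty\kappa_t*\big(\mu_{c_B(t^a\cdot)b_1}*\sigma\big)\frac{dt}t\in\mathcal J.$$
The multipliers $c_B(t^a\cdot)b_1$ are bounded in $C_c^\infty$ uniformly in $B$ and $t$. For each $t$ they converge to $b_1$ as $B\to\infty$. By (F1) and dominated convergence, the integral converges in $\mathcal S_0$ to $K_\kappa*\mu_{b_1}*\sigma=\mu_{b_1}*\sigma$.

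*Step 4. Proof of $(P_j)$.*

Let $u\in\mathcal V$ and $b_1\in C_c^\infty(\mathbb R\setminus0)$. By Step 3, $b_1(D)u$ is a polynomial. It is fixed by $b_2(D)$ whenever $b_2\in C_c^\infty(\mathbb R\setminus0)$ equals $1$ on $\operatorname{supp}b_1$, so it is zero. Thus each function $s\mapsto u(x\exp sX)$ has spectrum in $\{0\}$, and is a polynomial.

Fix $x_1,\dots,x_{j-1}$. The map
$$(s,y)\mapsto(x_1,\dots,x_{j-1},0,y)\exp(sX),\qquad (s,y)\in\mathbb R\times\mathbb R^{n-j},$$
parametrizes the corresponding slice of $G$, and both it and its inverse are polynomial. In these coordinates $u$ is a polynomial in $s$ for fixed $y$. By $(P_{j+1})$, it is also a polynomial in $y$ for fixed $s$. The degrees are bounded because $u$ has polynomial growth. Hence $u$ is jointly polynomial, which is $(P_j)$.

The induction gives $\mathcal J=\mathcal S_0$, contradicting $\psi\notin\mathcal J$. This proves (7.1) and Theorem D. ∎

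## References

[B] J. Bourgain, New Banach space properties of the disc algebra and $H^\infty$, *Acta Math.* 152 (1984).

[BV] T. Bruno, J. T. van Velthoven, Hardy spaces and dilations on homogeneous groups, arXiv:2307.01698.

[Ca] L. Carleson, Two remarks on $H^1$ and BMO, *Adv. Math.* 22 (1976).

[CCLLO] P. Chen, M. Cowling, M.-Y. Lee, J. Li, A. Ottazzi, Flag Hardy space theory on Heisenberg groups and applications, arXiv:2102.07371.

[CFLY] M. Cowling, Z. Fan, J. Li, L. Yan, Characterizations of product Hardy spaces on stratified groups by singular integrals and maximal functions, arXiv:2210.01265.

[CG] M. Christ, D. Geller, Singular integral characterizations of Hardy spaces on homogeneous groups, *Duke Math. J.* 51 (1984).

[CGGP] M. Christ, D. Geller, P. Głowacki, L. Polin, Pseudodifferential operators on groups with dilations, *Duke Math. J.* 68 (1992).

[Ch] M. Christ, On the regularity of inverses of singular integral operators, *Duke Math. J.* 57 (1988).

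[CMS] R. Coifman, Y. Meyer, E. M. Stein, Some new function spaces and their applications to harmonic analysis, *J. Funct. Anal.* 62 (1985).

[CZ] A. P. Calderón, A. Zygmund, On higher gradients of harmonic functions, *Studia Math.* 24 (1964).

[Dz] J. Dziubański, Remark on commutative approximate identities on homogeneous groups, *Proc. Amer. Math. Soc.* 114 (1992).

[FeS] C. Fefferman, E. M. Stein, $H^p$ spaces of several variables, *Acta Math.* 129 (1972).

[Fo] G. B. Folland, *A Course in Abstract Harmonic Analysis*, CRC Press, 1995.

[FoS] G. B. Folland, E. M. Stein, *Hardy Spaces on Homogeneous Groups*, Princeton University Press, 1982.

[G1] P. Głowacki, An inversion problem for singular integral operators on homogeneous groups, *Studia Math.* 87 (1987).

[G2] P. Głowacki, The Rockland condition for nondifferential convolution operators II, *Studia Math.* 98 (1991).

[Ga] J. B. Garnett, *Bounded Analytic Functions*, Academic Press, 1981.

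[HN] B. Helffer, J. Nourrigat, Caractérisation des opérateurs hypoelliptiques homogènes invariants à gauche sur un groupe de Lie nilpotent gradué, *Comm. Partial Differential Equations* 4 (1979).

[HRRV] G. Hu, D. Rottensteiner, M. Ruzhansky, J. T. van Velthoven, Besov and Triebel–Lizorkin spaces on homogeneous groups, arXiv:2501.08997.

[HS] W. Hebisch, A. Sikora, A smooth subadditive homogeneous norm on a homogeneous group, *Studia Math.* 96 (1990).

[Hu] A. Hulanicki, A functional calculus for Rockland operators on nilpotent Lie groups, *Studia Math.* 78 (1984).

[Sa] S. Sato, Hardy spaces on homogeneous groups and Littlewood–Paley functions, arXiv:1905.04015.

[ST] J.-O. Strömberg, A. Torchinsky, *Weighted Hardy Spaces*, Lecture Notes in Math. 1381, Springer, 1989.

[SW] E. M. Stein, G. Weiss, On the theory of harmonic functions of several variables I, *Acta Math.* 103 (1960).

[U] A. Uchiyama, Characterization of $H^p(\mathbb R^n)$ in terms of generalized Littlewood–Paley $g$-functions, *Studia Math.* 81 (1985).
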